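\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\numberwithin{equation}{subsection}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\kf}{\mathfrak{k}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\hr}{\mathfrak{h}^{\mathrm{reg}}}
\newcommand{\git}{/\!\!/}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rp}{Rep}
\DeclareMathOperator{\spec}{Spec}

\begin{document}

\title[Cherednik algebras and visible representations]{Rational Cherednik algebras and differential operators on visible representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
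Among all representations $V$ of connected reductive groups with flat moment map, we characterise those whose quantum Hamiltonian reductions are spherical subalgebras of rational Cherednik algebras. They are the representations with finitely many nilpotent orbits which satisfy a trace condition on stabilisers. The framed cyclic quiver of \cite{Go} is one case. The main step is a proof, without classification, that every representation with finitely many nilpotent orbits is polar, and therefore cofree. We also prove the conjecture of \cite{BLLT} up to normalisation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Differential operators give one of the main geometric approaches to rational Cherednik algebras. Building on \cite{GG} and \cite{O}, Gordon proved that the spherical algebra of $S_n\wr C_\ell$ is a quantum Hamiltonian reduction of the differential operators on a representation space of the framed cyclic quiver, for all values of the parameters, \cite[Theorem 1.4]{Go}. There are now versions for the other wreath products, \cite{EGGO} and \cite{Lo}, and for cyclotomic double affine Hecke algebras, \cite{W}. In this paper we replace the quiver by an arbitrary representation with flat moment map, and find exactly when Gordon's conclusion holds.

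\subsection{}\label{notation}
Let $G$ be a connected complex reductive group with Lie algebra $\g$, and let $V$ be a finite dimensional representation. Write $\pi:V\to V\git G$ for the quotient and $\N(V)=\pi^{-1}(0)$ for the null cone. One calls $V$ \emph{visible} if $\N(V)$ has finitely many orbits, \emph{locally free} if a general point has finite stabiliser, and \emph{stable} if a general orbit is closed. We will also use the following condition.
\begin{enumerate}
\item[(T)] If $x$ is any point of a general fibre of $\pi$ and $\g_x\neq0$, then $\Tr_V$ is non--zero on $\g_x$.
\end{enumerate}

The moment map $\mu:V\oplus V^*\to\g^*$ is given by $\mu(x,y)(\xi)=y(\xi x)$. Its fibres are taken scheme--theoretically. Let $\tau:\g\to D(V)$ be the differential of the action. For a character $\chi$ of $\g$ set
$$R_\chi=\left(\frac{D(V)}{D(V)(\tau-\chi)(\g)}\right)^G.$$
This algebra is filtered by order and graded by the dilations of $V$. The spherical algebra $U_\kappa(W)$ of a complex reflection group $W\subset GL(\h)$, recalled in \ref{cher}, is filtered and graded in the same way.

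\subsection{}\label{main}
In the following statement isomorphisms are required to respect the filtrations and gradings.

\begin{thm}
The following are equivalent for any $(G,V)$.
\begin{enumerate}
\item $V$ is visible and locally free, and satisfies {\rm(T)}.
\item $\mu$ is flat, and there is a complex reflection group $W$ such that for every $\chi$ we have $R_\chi\cong U_\kappa(W)$ for some $\kappa$.
\item $\mu$ is flat, and $R_\chi\cong U_\kappa(W)$ for some $\chi$, $W$ and $\kappa$.
\end{enumerate}
In {\rm(1)}, condition {\rm(T)} is automatic if $V$ is stable or if $\mu^{-1}(0)$ is reduced.
\end{thm}

The isomorphism is a radial parts map, and \eqref{kappa} gives $\kappa$ explicitly.

\subsection{}\label{geom}
Condition (1) mentions no reflection group, so one has to be found. Following \cite{DK}, $V$ is \emph{polar} if, for some $v$ whose orbit is closed and of maximal dimension among closed orbits, the space $\h=\{x\in V:\g x\subseteq\g v\}$ has dimension $\dim V\git G$. Then $\h$ is called a Cartan subspace, and $W=N_G(\h)/Z_G(\h)$ is a complex reflection group. There is a finite injective morphism
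\begin{equation}\label{chev}
(\h\oplus\h^*)/W\longrightarrow\mu^{-1}(0)\git G,
\end{equation}
by \cite[Proposition 3.3]{BLLT}. The next result needs no flatness.

\begin{thm}
The following are equivalent for any $(G,V)$.
\begin{enumerate}
\item $V$ is visible.
\item $\C[\mu^{-1}(0)]^G$ is a finite module over $\C[V]^G\otimes\C[V^*]^G$.
\item $V$ is polar and \eqref{chev} is bijective.
\end{enumerate}
In particular, if $V$ is visible then $\C[V]^G$ is a polynomial ring and $\C[V]$ is free over it.
\end{thm}

The last assertion is the visible case of Popov's conjecture on equidimensional representations, \cite[\S8.7]{PV}. Visibility was known to imply polarity for irreducible representations of simple groups, by classification, \cite{DK}, and for tori, \cite{Bu}. Conjecture 1.1 of \cite{BLLT} predicts that, for $V$ visible and polar, \eqref{chev} is an isomorphism onto the reduced scheme. The theorem shows that it is the normalisation, and a homeomorphism.

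\subsection{}
The closest earlier results are in \cite{BLLT} and \cite{BLNS}. The first paper proves that \eqref{chev} is an isomorphism when $V$ is visible, locally free, \emph{stable and polar}. The second maps $R_\chi$ to a spherical algebra when $V$ is polar and $\chi$ is a combination of the weights of the factors of the discriminant. Together they give the isomorphism of Theorem \ref{main} in the stable polar case. They do not contain Gordon's theorem, since the framed quiver is not stable and its parameter $k$ does not come from the discriminant. We remove polarity, replace stability by the necessary and sufficient condition (T), treat every character, and prove the converse.

Two methods are borrowed. The dimension count in \ref{flat} goes back to \cite{Pa} and \cite{GG}. The calculation of $\kappa$ from rank one slices and their $b$--functions follows \cite{Le} and \cite{BLNS}.

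\subsection{}
In Section 4 we recover Gordon's isomorphism and realise spherical algebras of the exceptional groups $G_7$, $G_8$, $G_{11}$ and $G_{19}$. One might hope that visibility alone makes $R_0$ a spherical algebra. We show that this is false for a locally free representation, and also for a stable one, the symmetric space of $(F_4,\mathrm{Spin}_9)$. We do not settle whether $(\mu^{-1}(0)\git G)_{\mathrm{red}}$ is normal for every visible $V$, which is what remains of \cite[Conjecture 1.1]{BLLT}.

\section{Visible representations}

\subsection{}\label{prelim}
Put $P=\C[V]^G$, $P^*=\C[V^*]^G$ and $r=\dim V\git G$. Let
$$A=A(G,V)=\C[\mu^{-1}(0)]^G,\qquad Z=\spec A.$$
The algebra $A$ is bigraded by the degrees in $x$ and $y$. Its parts of bidegree $(*,0)$ and $(0,*)$ are $P$ and $P^*$.

Fix a maximal compact subgroup $K\subset G$, with Lie algebra $\kf$, and a $K$--invariant Hermitian form on $V$, linear in the first variable. For $u\in V$ set $\bar u=\ip{-}{u}\in V^*$. A vector $v$ is \emph{minimal} if $\ip{\g v}{v}=0$. By \cite{KN}, an orbit is closed if and only if it contains a minimal vector, and its minimal vectors then form one $K$--orbit. The pair $(x,\bar u)$ is a minimal vector lying in $\mu^{-1}(0)$ if and only if
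\begin{equation}\label{minimal}
\ip{\xi x}{u}=\ip{\xi u}{x}=0,\qquad \ip{\xi x}{x}=\ip{\xi u}{u}\qquad\text{for all }\xi\in\g.
\end{equation}

Let $v\in V$ be minimal. Its stabiliser $L$ is the complexification of $K_v$, and it acts on the slice $S=(\g v)^\perp$. Write $S=S^L\oplus E$ as an orthogonal sum. Luna's theorem, \cite{Lu}, gives a saturated affine neighbourhood $S'$ of $0$ in $S$ such that $[g,s]\mapsto g(v+s)$ induces an \'etale map $S'\git L\to V\git G$ and an isomorphism
\begin{equation}\label{luna}
G\times^LS'\cong V\times_{V\git G}S'\git L.
\end{equation}
In particular the fibre of $\pi$ through $v$ is $G\times^L\N(S)$, and the Luna stratum through $\pi(v)$ has dimension $\dim S^L$. It is standard that if $V$ is visible then every fibre of $\pi$ has finitely many orbits (see \cite[\S4]{BLLT}). So slices of visible representations are visible.

\subsection{}\label{finite}
Let $Z_0\subseteq Z$ be the set of points lying over $(0,0)\in V\git G\times V^*\git G$. By the graded Nakayama lemma, $A$ is finite over $P\otimes P^*$ if and only if $Z_0=\{0\}$.

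\begin{prop}
$V$ is visible if and only if $Z_0=\{0\}$.
\end{prop}

\begin{proof}
Suppose that $V$ is visible and $Z_0\neq\{0\}$. The torus $(\C^*)^2$ which scales $x$ and $y$ has a fixed point on the projectivisation of $Z_0$. So some $z\in Z_0\setminus\{0\}$ has a one--dimensional stabiliser. Choose a non--constant bihomogeneous $F\in A$ with $F(z)\ne0$, of bidegree $(b,a)$. Since $z\in Z_0$, both $a$ and $b$ are positive. The stabiliser of $z$ fixes $F$, so it contains $(t^a,t^{-b})$ for every $t\in\C^*$.

Represent $z$ by a minimal vector $(x,\bar u)$. Then $x\neq0$. For $|t|=1$ the vector $(t^ax,t^{-b}\bar u)$ is minimal and represents $z$, so it lies in $K(x,\bar u)$. Differentiating at $t=1$ gives $h\in\sqrt{-1}\,\kf$ with
$$hx=ax,\qquad hu=bu.$$
Hence $sx+tu\in\N(V)$ for all $(s,t)\in\C^2$. By visibility a dense open subset of $\C^2$ is mapped into a single orbit. Differentiating in $s$, we find non--zero $s,t$ and $\xi\in\g$ with $x=\xi(sx+tu)$. Now \eqref{minimal} gives
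$$\ip xx=s\ip{\xi x}{x}=s\ip{\xi u}{u}=\frac st\ip xu=\frac{s}{ta}\ip{hx}{u}=0,$$
a contradiction.

Conversely, suppose that $Z_0=\{0\}$, and let $\Lambda=\{(x,y)\in\mu^{-1}(0):x\in\N(V)\}$. Let $\widetilde G=G\times\C^*$, where $t\in\C^*$ acts by $(t^{-1}x,ty)$. If $z\in Z$ is the image of a point of $\Lambda$, the image of $t\cdot z$ in $V\git G\times V^*\git G$ tends to zero with $t$. By finiteness $t\cdot z\to0$. So $\Lambda$ lies in the null cone of $\widetilde G$. In particular the invariant $y(x)$ vanishes on $\Lambda$, and therefore so does the moment map of $\widetilde G$.

We finish with the usual isotropy argument. By the Hilbert--Mumford criterion $\Lambda$ is a finite union of sets $\widetilde G\cdot Y$, where $Y\subseteq\Lambda$ is smooth and lies in the positive weight space of a one--parameter subgroup. Such a weight space is isotropic. Since the moment map vanishes on $Y$, the symplectic form pulls back to zero on $\widetilde G\times Y$. Thus $\dim\Lambda\le\dim V$. Let $\N_d$ be the union of the $d$--dimensional orbits in $\N(V)$. If it is non--empty, its preimage in $\Lambda$ has dimension $\dim\N_d+\dim V-d$. So $\dim\N_d\le d$, and $\N_d$ consists of finitely many orbits.
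\end{proof}

\subsection{}\label{gauss}
Let $V^s$ be the open set of points with closed orbit and finite stabiliser. We first prove polarity when this set is non--empty, by showing that the conormal spaces to its orbits are all conjugate.

\begin{lem}
Suppose that $V$ is visible and that $v_0\in V^s$ is minimal. Then $\g x\subseteq\g v_0$ for all $x\in(\g v_0)^\perp$.
\end{lem}

\begin{proof}
We have $\dim V=\dim G+r$, and may assume $r\ge1$. Let $\Omega$ be the set of $r$--dimensional subspaces of $V^*$ which meet $\N(V^*)$ only in $0$. Choose a homogeneous system of parameters of $P^*$ consisting of $r$ forms of the same degree. Their resultant on the tautological bundle is a section of an ample line bundle on the Grassmannian, and $\Omega$ is its non--vanishing locus. So $\Omega$ is an affine $G$--variety. For $x\in V^s$ let $\gamma(x)\subseteq V^*$ be the annihilator of $\g x$.

\smallskip
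(a) \emph{Let $v$ be minimal, with stabiliser $L$ and slice $S$. If $0\neq u\in S$ is minimal for $L$, then $\bar u\notin\N(V^*)$.}

The points $(v,t\bar u)$ with $t>0$ belong to $\mu^{-1}(0)$. Their $G$--orbits are closed, because $Gv$ and $L\bar u$ are closed. These orbits are distinct, because the $t\bar u$ are $L$--minimal vectors of different lengths. If $\bar u$ were in $\N(V^*)$, there would be infinitely many points of $Z$ over $(\pi(v),0)$. This contradicts Proposition \ref{finite}.

Taking $v\in V^s$ in (a) shows that $\gamma$ is a $G$--equivariant morphism $V^s\to\Omega$.

\smallskip
(b) \emph{If $\Phi\in\C[\Omega]^G$ then $\Phi\circ\gamma$ is constant.}

The function $\Phi\circ\gamma$ is regular on the open subset $V^s/G$ of the normal variety $V\git G$, and it is invariant under dilations. So it is enough to show that it has no poles. Suppose it has a pole along a prime divisor, and let $v$ be a minimal vector over a general point of that divisor. Then $v\notin V^s$, and $|\Phi\gamma(x)|\to\infty$ as $x\to v$ in $V^s$.

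The Luna stratum through $\pi(v)$ has dimension at least $r-1$, so $\dim E\git L\le1$. By \eqref{luna}, $E$ contains a closed $L$--orbit with finite stabiliser. Let $w$ be an $L$--minimal vector in it. Since $L$ is infinite, $w\neq0$. It follows that $\dim E\git L=1$ and that $E=\C w\oplus\lf w$, an orthogonal sum. For small $t\ne0$ we have $v+tw\in V^s$, again by \eqref{luna}. If $\mathfrak q$ is a complement to $\lf$ in $\g$, then
$$\g(v+tw)=\mathfrak q(v+tw)\oplus\lf w\longrightarrow\g v\oplus\lf w\qquad\text{as }t\to0.$$
So $\gamma(v+tw)$ tends to $\{\bar u:u\in S^L\oplus\C w\}$. Every vector of $S^L\oplus\C w$ is $L$--minimal, so the limit belongs to $\Omega$ by (a). Hence $\Phi\gamma(v+tw)$ is bounded, a contradiction.

\smallskip
(c) \emph{For $x\in V^s$ the orbit $G\gamma(x)$ is closed in $\Omega$.}

We may take $x$ minimal, so that $\bar x\in\gamma(x)$. Suppose that $g_n\gamma(x)\to N\in\Omega$. The sequence $g_n\bar x$ is bounded, since otherwise a subsequence of $g_n\bar x/\|g_n\bar x\|$ would converge to a unit vector of $N\cap\N(V^*)$. The orbit of $\bar x$ is closed and its stabiliser is finite, so its orbit map is proper. Thus a subsequence of $g_n$ converges, and $N\in G\gamma(x)$.

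\smallskip
Invariants separate closed orbits, so (b) and (c) show that $\gamma(V^s)$ is a single orbit. Therefore $\{x:\g x\subseteq\g v_0\}$ meets every orbit in $V^s$, and has dimension at least $r$. If $x$ is in this subspace then $\ip{\g x}{v_0}=0$, that is $x\in(\g v_0)^\perp$. The latter space has dimension $r$, so the two are equal.
\end{proof}

\subsection{}\label{polar}
The general case is obtained by passing to the fixed points of a principal stabiliser.

\begin{prop}
Every visible representation is polar.
\end{prop}

\begin{proof}
Let $v$ be a minimal vector over the open Luna stratum. Write $M$ for its stabiliser and $\h\oplus E_0$ for its slice, where $\h$ is the $M$--fixed part. Then $v\in\h$, $\dim\h=r$ and $\C[E_0]^M=\C$.

Let $G'$ be the image of $Z_G(M)^\circ$ in $GL(V^M)$. For $x\in V^M$ we have $\g x\cap V^M=\g^Mx$, so $G'x$ is open in $Gx\cap V^M$. Hence each $G$--orbit meets $V^M$ in finitely many $G'$--orbits, and $(G',V^M)$ is visible. The vector $v$ is minimal for $G'$ and has trivial stabiliser in $G'$, and $V^M=\g^Mv\oplus\h$. Lemma \ref{gauss} gives $\ip{\g^M\h}{\h}=0$. Averaging over $K_v$, we deduce that
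\begin{equation}\label{orth}
\ip{\g\h}{\h}=0.
\end{equation}

For $x,u\in\h$ consider $\beta_{x,u}(\xi,\zeta)=\ip{\xi\zeta x}{u}$. By \eqref{orth} this is a symmetric $M$--invariant bilinear form on $\g/\m$. We claim that it is non--degenerate if $\g_x=\g_u=\m$. Let $N$ be its radical. The map $\zeta\mapsto\zeta x$ embeds $N$ in $(\g u\oplus\h)^\perp$, which is isomorphic to $E_0$ as an $M$--module. Both $\g/\m=(\kf/\kf_v)\otimes\C$ and $(\g/\m)/N$ are orthogonal $M$--modules. A module is orthogonal precisely when dual irreducibles occur equally often and symplectic irreducibles occur with even multiplicity. So $N$ is orthogonal too. As $E_0$ has no non--zero quadratic invariant, $N=0$.

Choose $\xi_1,\dots,\xi_c\in\kf$ giving a basis of $\g/\m$, and put $\lambda(x)=\xi_1x\wedge\dots\wedge\xi_cx$ for $x\in\h$. Then
$$\Delta(x,u)=\ip{\lambda(x)}{\lambda(u)}=\pm\det\beta_{x,u}$$
is a polynomial in $(x,\bar u)$. By the claim it vanishes only where $\lambda(x)=0$ or $\lambda(u)=0$. So each of its irreducible factors involves only one of the two variables, and
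$$|\Delta(x,v)|^2=\Delta(x,v)\Delta(v,x)=\Delta(x,x)\Delta(v,v).$$
This is equality in the Cauchy--Schwarz inequality, so $\lambda(x)\in\C\lambda(v)$. Thus $\g x=\g v$ for general $x\in\h$, and $\g\h\subseteq\g v$. The space $\{x:\g x\subseteq\g v\}$ has dimension at most $r$ by \cite[Proposition 2.2]{DK}, so it equals $\h$.
\end{proof}

\subsection{Proof of Theorem \ref{geom}}\label{bij}
Let $V$ be visible and take $\h$ as above. We use the following results of \cite[\S2]{DK}:
\begin{itemize}
\item $W$ is a unitary reflection group and restriction gives $P\cong\C[\h]^W$;
\item $\C[V]$ is free over $P$;
\item the slice at any $v\in\h$ is polar, with Cartan subspace $\h$.
\end{itemize}
Identify $\h^*$ with $\bar\h\subseteq V^*$. The morphism \eqref{chev} corresponds to the restriction map
$$\rho:A\longrightarrow B=\C[\h\oplus\h^*]^W.$$

Proposition \ref{finite} shows that (1) and (2) are equivalent, and (3) implies $Z_0=\{0\}$. By Proposition \ref{polar} it remains to prove that, for visible $V$, the orbit closure of any $(x,y)\in\mu^{-1}(0)$ meets $\h\oplus\bar\h$. We use induction on $\dim V$, and so may assume $V^G=0$. If $x$ and $y$ are both in the null cones, the orbit closure contains $0$ by Proposition \ref{finite}.

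Otherwise, by symmetry, we may suppose that $\pi(x)=\pi(v)$ with $0\ne v\in\h$. After conjugation $x=v+s$ with $s\in\N(S)$. The moment map of $(L^\circ,S)$ vanishes at $(s,y|_S)$, and $\dim S<\dim V$. By induction there are $l_n\in L^\circ$ such that $l_n(s,y|_S)$ converges to a point $(s',\bar u|_S)$ with $s',u\in\h$. The vector $s'$ is minimal and lies in $\N(S)$, so it is zero. Thus $l_nx\to v$. If $\mathfrak q$ is a complement to $\lf$ in $\g$, then $l_ny$ vanishes on $\mathfrak q\,l_nx$, and these subspaces converge to the complement $\g v$ of $S$. Hence $l_n(x,y)\to(v,\bar u)$. \qed

\subsection{}\label{local}
For the rest of this section $V$ is visible and locally free. Let $v\in\h$, with stabiliser $L$ and slice $S=S^L\oplus E$, and let $\hat P$ be the completion of $P$ at $\pi(v)$. By \eqref{luna} and $P\cong\C[\h]^W$, this is the completion at the origin of both $\C[S]^L$ and $\C[\h]^{W_v}$. So restriction is an isomorphism $\C[S]^L\cong\C[\h]^{W_v}$. The Cartan subspace $\h$ of $S$ contains $S^L$, and comparing linear invariants gives $S^L=\h^{W_v}$. We need two cases.

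\begin{enumerate}
\item[(i)] $v$ is in the set $\hr$ where $W$ acts freely. Then $S^L=\h$, so $(L,E)\cong(M,E_0)$. Every fibre of $\pi$ over $\hr/W$ is therefore isomorphic to $G\times^ME_0$.
\item[(ii)] $v$ is a general point of a reflecting hyperplane $H=\ker\alpha_H$, so that $W_v=W_H$ is cyclic of order $\ell_H$. Then $S^L=H$ and $\C[E]^L=\C[f]$, where $f|_\h=\alpha_H^{\ell_H}$. Define $f^*\in\C[E^*]^L$ by $f^*(\bar u)=\overline{f(u)}$.
\end{enumerate}

The algebra $\C[\mu^{-1}(0)]$ is the symmetric algebra of the cokernel of $\g\otimes\mathcal O_V\to T_V$. This cokernel commutes with \'etale pullback, and on $G\times^LS'$ it is induced from the corresponding cokernel for $(L,S')$. Thus \eqref{luna} gives
\begin{equation}\label{base}
\C[S']^L\otimes_PA\cong\C[S']^L\otimes_{\C[S]^L}\bigl(\C[T^*S^L]\otimes A(L,E)\bigr).
\end{equation}
On points this is $(v+s,y)\mapsto(s,y|_S)$. After tensoring with $\hat P$ it therefore identifies $\rho$ with the restriction map $A(L,S)\to\C[\h\oplus\h^*]^{W_v}$.

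\subsection{}\label{flat}
Write $A_m$ and $B_m$ for the parts of degree $m$ in $y$.

\begin{lem}
The map $\mu$ is flat, and $A_m$ and $B_m$ are free $P$--modules of finite rank.
\end{lem}

\begin{proof}
A general fibre of $\pi$ has a dense orbit, so $\dim V=\dim G+r$. The zero fibre of $(\mu,\pi):V\oplus V^*\to\g^*\times\h/W$ is a finite union of conormal bundles. It has dimension $\dim V$, hence codimension $\dim G+r$. So the components of $(\mu,\pi)$ form a homogeneous regular sequence. It follows that $\mu$ is flat and that $\C[\mu^{-1}(0)]$ is free over $P$. Now $A_m$ and $B_m$ are finitely generated graded summands of the free modules $\C[\mu^{-1}(0)]$ and $\C[\h\oplus\h^*]$.
\end{proof}

\subsection{}\label{trace}
Condition (T) enters through the general slice.

\begin{lem}
The graded algebra $A(M,E_0)$ is finite dimensional. It equals $\C$ if and only if {\rm(T)} holds.
\end{lem}

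\begin{proof}
The group $M$ has finitely many orbits on $E_0$, so the first statement follows from Proposition \ref{finite} applied to $M^\circ$. We have $\dim E_0=\dim M$, so the components of the moment map $\mu_0$ of $(M,E_0)$ form a regular sequence, as in \ref{flat}. Put $\theta=\Tr_{E_0}\in\m^*$ and $X=\mu_0^{-1}(\theta)$. Then $\gr\C[X]=\C[\mu_0^{-1}(0)]$, and so $\dim A(M,E_0)=\dim\C[X]^M$.

Since $\g/\m$ is self--dual, $\theta=\Tr_V|_\m$. A point $u\in E_0$ is in the image of $X$ if and only if $\theta$ vanishes on $\m_u=\g_{v+u}$. So (T) says exactly that $X$ lies over the open orbit of $E_0$.

The open orbit is the non--vanishing locus of $p(u)=\det(\m\to E_0,\ \xi\mapsto\xi u)$, and $dp_u(\xi u)=\theta(\xi)p(u)$. Over this orbit, therefore, the scheme $X$ is the graph $X^\circ$ of $d\log p$, which is a single reduced $M$--orbit. The graph is closed in $T^*E_0$, because $\frac{d}{dt}\log p(u(t))$ has a pole on any arc $u(t)$ approaching $\{p=0\}$ from the open orbit. If (T) holds then $X=X^\circ$ and $\C[X]^M=\C$. If it fails then $X^\circ$ is a proper open and closed subset of $X$, and $\dim\C[X]^M\ge2$.
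\end{proof}

\subsection{}\label{classical}
We can now prove the commutative form of the main theorem.

\begin{prop}
If {\rm(T)} holds then $\rho:A\to B$ is an isomorphism. Conversely, {\rm(T)} holds if $A$ is reduced.
\end{prop}

\begin{proof}
Assume (T) and consider the map of free $P$--modules $\rho_m:A_m\to B_m$. By \eqref{base} and Lemma \ref{trace} it is an isomorphism over $\hr/W$. So the ranks agree, and $\det\rho_m$ can vanish only on the discriminant.

In case \ref{local}(ii), the algebra $\C[\h\oplus\h^*]^{W_H}$ is generated by $\C[T^*H]$ and the restrictions of $f$, of $f^*$ and of the pairing on $E\oplus E^*$. All of these belong to $A(L,S)$. So $\rho_m$ is surjective at a general point of each component of the discriminant, and $\det\rho_m$ is a unit.

If $A$ is reduced then so is the \'etale $A$--algebra \eqref{base}, and hence so is $A(M,E_0)$. Being finite dimensional and connected graded, it equals $\C$. Lemma \ref{trace} gives (T).
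\end{proof}

\section{Differential operators}

\subsection{The spherical algebra}\label{cher}
Let $W\subset GL(\h)$ be a complex reflection group. For a reflecting hyperplane $H$ and $i\in\mathbb Z/\ell_H\mathbb Z$, let $e_{H,i}\in\C W_H$ be the primitive idempotent which fixes $\alpha_H^i$. Choose scalars $\kappa_{H,i}$ depending only on $i$ and the $W$--orbit of $H$. The rational Cherednik algebra $\mathsf H_\kappa\subset D(\hr)\rtimes W$ is generated by $\C[\h]$, $W$ and the Dunkl operators
$$T_y=\partial_y+\sum_H\frac{\alpha_H(y)}{\alpha_H}\sum_i\ell_H\kappa_{H,i}e_{H,i}\qquad(y\in\h).$$
As in \cite{BLNS} we do not require $\kappa_{H,0}=0$. Twisting by $\prod_H\alpha_H^{\ell_H\kappa_{H,0}}$ reduces to that case.

With $e=|W|^{-1}\sum_ww$, the spherical algebra is $U_\kappa=U_\kappa(W)=e\mathsf H_\kappa e$. Its action on invariant functions embeds it in $D(\hr/W)$, and $\gr U_\kappa=B$ for the order filtration, \cite[Theorem 1.3]{EG}. In rank one, with coordinate $x$ and $z=x^\ell$, we have $Tx^j=(j+\ell\kappa_j)x^{j-1}$. Hence
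\begin{equation}\label{rankone}
T^\ell z^s=\ell^\ell\prod_{i=0}^{\ell-1}\Bigl(s-\frac i\ell+\kappa_{-i}\Bigr)z^{s-1}.
\end{equation}

\subsection{Semi--invariants}\label{semi}
Until \ref{end} we assume that $V$ is visible and locally free and satisfies (T). Let
$$V^\circ=\{x\in V:\pi(x)\in\hr/W,\ \g_x=0\}.$$
By \ref{local}(i) each fibre of $\pi$ over $\hr/W$ is irreducible and meets $V^\circ$ in its open orbit. So $V^\circ\to\hr/W$ is a geometric quotient. Let $d_1,\dots,d_a$ be irreducible equations for the divisorial components of $V\setminus V^\circ$. They are homogeneous and semi--invariant, say $\tau(\xi)d_j=\theta_j(\xi)d_j$.

\begin{lem}
The $\theta_j$ span the space of characters of $\g$.
\end{lem}

\begin{proof}
Let $\psi$ be a character of $G$. As $V$ is locally free, Rosenlicht's theorem gives an invariant rational function on $V\times\C_\psi$ which does not belong to $\C(V)$. Write it as a quotient of two semi--invariant polynomials of the same weight, and expand them in powers of the last coordinate. Two different powers occur. So a non--zero power of $\psi$ is a ratio of weights of semi--invariants on $V$.

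It now suffices to show that an irreducible semi--invariant $d$ whose zero set meets $V^\circ$ is invariant. The fibres of $\pi$ on $V^\circ$ are orbits, so this zero set dominates an irreducible hypersurface $\{p=0\}\subset\h/W$ which meets $\hr/W$. The map $\pi$ is flat, and its general fibre over this hypersurface is irreducible. So $p\circ\pi$ has irreducible zero set, and is a scalar multiple of a power of $d$. As $G$ is connected, $d$ is invariant.
\end{proof}

\subsection{Radial parts}\label{radial}
Given $\chi$, write $\chi=\sum\sigma_j\theta_j$ and put $d^\sigma=\prod d_j^{\sigma_j}$. For $D\in D(V)^G$ and $\phi\in\C[\hr/W]$ set
$$\rad(D)(\phi)=d^{-\sigma}D(\phi\,d^\sigma)\in\C[V^\circ]^G=\C[\hr/W].$$
The operators $(\tau-\chi)(\g)$ kill $\phi\,d^\sigma$. We obtain a homomorphism $\rad:R_\chi\to D(\hr/W)$ which respects the filtrations and gradings. Call its image $\mathcal R$.

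\begin{lem}
The map $\rad:R_\chi\to\mathcal R$ is an isomorphism of filtered algebras, and $\gr\mathcal R=B$.
\end{lem}

\begin{proof}
Let $D\in D(V)^G$ have order at most $m$ and symbol $F$, and let $\phi\in P$. Taking the commutator with $\phi$ a total of $m$ times shows that the symbol of $\rad(D)$, evaluated on $d\phi$, is the invariant function $x\mapsto F(x,d\phi_x)$. For $x\in\hr$ the covector $d\phi_x$ is $G_x$--invariant and kills $\g x$, so it lies in $\bar\h$. Hence the composite
$$A\twoheadrightarrow\gr R_\chi\longrightarrow\gr D(\hr/W)$$
is $\rho$. By Proposition \ref{classical} the second map is injective with image $B$.
\end{proof}

\subsection{The parameter}\label{param}
Take one hyperplane $H$ from each $W$--orbit, and use the notation of \ref{local}(ii). Let $d_{j,H}$ be the homogeneous term of lowest degree in the polynomial $s\mapsto d_j(v+s)$ on $S$. We claim that $d_{j,H}$ is an $L$--semi--invariant polynomial on $E$ and that
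\begin{equation}\label{unit}
d_j(v+s)=u_j(s)\,d_{j,H}(s),\qquad u_j\in\C[S]^L,\quad u_j(0)=1.
\end{equation}
Indeed, by \eqref{luna}, the set of $s$ with $v+s\notin V^\circ$ agrees near $0$ with $H\times\Sigma$, where $\Sigma\subsetneq E$ is the cone of points $w$ with $f(w)=0$ or $\lf_w\ne0$. So every irreducible factor of $d_j(v+s)$ vanishing at $0$ is a homogeneous polynomial on $E$. The group $L$ permutes these factors up to scalars. The product of the other factors is semi--invariant and non--zero at $0$, hence invariant. This proves the claim.

Put $d_H^\sigma=\prod d_{j,H}^{\sigma_j}$, and regard $f^*$ as a constant coefficient operator on $E$. As $L\times\C^*$ has a dense orbit in $E$, an $L$--invariant rational function of degree zero is constant. Hence
$$f^*(\partial)\bigl(f^sd_H^\sigma\bigr)=b_H(s)\,f^{s-1}d_H^\sigma$$
for a polynomial $b_H$ of degree at most $\ell_H$. The coefficient of $s^{\ell_H}$ is $f^{1-\ell_H}f^*(df)$. It is non--zero, since $df_w$ is a non--zero multiple of $\bar w$ for $0\ne w\in\h\cap E$. Ordering the roots in any way, we define $\kappa$ by
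\begin{equation}\label{kappa}
b_H(s)=\mathrm{const}\cdot\prod_{i=0}^{\ell_H-1}\Bigl(s-\frac{i}{\ell_H}+\kappa_{H,-i}\Bigr).
\end{equation}

\subsection{}\label{image}
It remains to identify the image of the radial parts map.

\begin{thm}
With $\kappa$ given by \eqref{kappa}, we have $\mathcal R=U_\kappa$ inside $D(\hr/W)$.
\end{thm}

\begin{proof}
Both algebras contain $P$ and have associated graded algebra $B$. By Lemma \ref{flat} their filtered pieces are free $P$--modules of finite rank. Both become $D(\hr/W)$ when the discriminant is inverted. A free module is the intersection of its localisations at the primes of height one. So, by faithful flatness, it is enough to prove $\hat P\otimes_P\mathcal R=\hat P\otimes_PU_\kappa$ in the situation of \ref{param}.

Write $\hat P=\C[[t_1,\dots,t_{r-1},z]]$, where the $t_i$ are coordinates on $H$ centred at $v$ and $z=\alpha_H^{\ell_H}$. Both sides are algebras of differential operators on $\hat P[z^{-1}]$. Indeed, Taylor's formula expresses the commutator of an operator with an element of $\hat P$ through its iterated commutators with elements of $P$. We will show that both sides contain
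\begin{equation}\label{gens}
\partial_{t_1},\dots,\partial_{t_{r-1}},\qquad z\partial_z,\qquad z^{-1}b_H(z\partial_z).
\end{equation}
The symbols of these operators generate $\hat P\otimes_PB$ over $\hat P$. So both sides will be generated by $\hat P$ and \eqref{gens}, and hence be equal.

Let $D\in D(S)^L$. The operator $1\otimes D$ on $G\times S'$ descends to a $G$--invariant operator on $G\times^LS'$. By \eqref{luna} this is an element of $\C[S']^L\otimes_PD(V)^G$. The pullback of $\phi\,d^\sigma$ to $G\times S'$ is a multivalued function on $G$, independent of $\phi$, times the restriction of $\phi\,d^\sigma$ to $v+S'$. By \eqref{unit}, therefore, $\hat P\otimes_P\mathcal R$ contains the operator
$$\phi\longmapsto(u\,d_H^\sigma)^{-1}D(\phi\,u\,d_H^\sigma),\qquad u=\prod u_j^{\sigma_j}\in\hat P^\times.$$
Conjugating by $u$ removes this unit. Now take $D$ to be $\partial_{t_i}$, the Euler operator of $E$, and $f^*(\partial)$. We obtain $\partial_{t_i}$, $\ell_Hz\partial_z$ plus a constant, and $z^{-1}b_H(z\partial_z)$.

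For $U_\kappa$ we argue as in \cite{BE}. The ring $\hat P\otimes_P\C[\h]$ is the product of the completions $\hat{\mathcal O}_{v'}$ of $\C[\h]$ at the points $v'\in Wv$. Let $\varepsilon$ be the idempotent of $\hat{\mathcal O}_v$. We have $\varepsilon w\varepsilon=0$ for $w\notin W_H$, and $\alpha_{H'}$ is invertible in $\hat{\mathcal O}_v$ for $H'\neq H$. So $\varepsilon T_y\varepsilon$ differs from the Dunkl operator $T_y^H$ of $W_H$ by an element of $\hat{\mathcal O}_v$. Thus $\varepsilon(\hat P\otimes_P\mathsf H_\kappa)\varepsilon$ contains the Cherednik algebra of $(W_H,\h)$.

If $D$ is a $W_H$--invariant element of that algebra, then $[W:W_H]\,e\varepsilon D\varepsilon e$ belongs to $\hat P\otimes_PU_\kappa$ and acts as $D$ on $\hat P[z^{-1}]=\hat{\mathcal O}_v^{W_H}[z^{-1}]$. Choose $y\perp H$ with $\alpha_H(y)=1$, and take $D$ to be $\partial_{t_i}$, $\alpha_HT_y^H$ and $(T_y^H)^{\ell_H}$. By \eqref{rankone} and \eqref{kappa} we obtain \eqref{gens} again.
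\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{end}
Lemmas \ref{flat}, \ref{semi} and \ref{radial} and Theorem \ref{image} show that (1) implies (2). Clearly (2) implies (3).

Assume (3). Over the open set of orbits of maximal dimension $c$, the set $\mu^{-1}(0)$ is a vector bundle of total dimension $2\dim V-c$. So flatness gives $c=\dim G$, and $V$ is locally free. Flatness also gives $\gr R_\chi=A$, by \cite[\S2]{H}. Hence $A\cong\C[\h\oplus\h^*]^W$ as bigraded algebras. This algebra is finite over the subalgebra generated in bidegrees $(*,0)$ and $(0,*)$, so $V$ is visible by Proposition \ref{finite}. It is reduced, so (T) holds by Proposition \ref{classical}.

Finally, let $V$ be visible and locally free. If $\mu^{-1}(0)$ is reduced then (T) holds by Proposition \ref{classical}. If $V$ is stable then a general fibre of $\pi$ is one orbit with finite stabiliser, and (T) is vacuous. \qed

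\section{Application: Quivers and counterexamples}

\subsection{The cyclic quiver}\label{cyclic}
Let $n,\ell>1$. Let $G=GL_n^\ell$ act on the space $V=\{(X_0,\dots,X_{\ell-1},i)\}$ of framed representations of the cyclic quiver, as in \cite{Go}. This representation is visible, \cite{BB}. The Cartan subspace consists of the points with $i=0$ and $X_0=\dots=X_{\ell-1}=\mathrm{diag}(x_1,\dots,x_n)$, and $W=S_n\wr C_\ell$. The general slice $(M,E_0)$ is the diagonal torus acting on $\C^n$. So $V$ is locally free and (T) holds.

Put $Y=X_0\cdots X_{\ell-1}$. Every character arises from a twist
$$d^\sigma=\det(i,Yi,\dots,Y^{n-1}i)^k\prod_j(\det X_j)^{\sigma_j}.$$

For $H=\{x_1=0\}$ we have $E=\C^\ell\oplus\C^n$ and $f=a_0\cdots a_{\ell-1}$, where $a_j$ is the $(1,1)$ entry of $X_j$. Up to a scalar $d_H^\sigma=(i_1\cdots i_n)^k\prod a_j^{\sigma_j}$. So $b_H$ is proportional to $\prod_j(s+\sigma_j)$, and $\kappa_{H,-j}=\sigma_j+j/\ell$.

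For $H=\{x_1=x_2\}$ we have $E=\mathfrak{sl}_2\oplus\C^n$, and $f$ is the invariant quadratic form in $a\in\mathfrak{sl}_2$. Up to a scalar $d_H^\sigma=(\det(i',ai')\,i_3\cdots i_n)^k$, where $i'=(i_1,i_2)$. As $\det(i',ai')$ is an isotropic linear form in $a$, the polynomial $b_H$ is proportional to $s(s+k+\frac12)$. So $\kappa_{H,0}=0$ and $\kappa_{H,1}=k+1$.

This recovers the isomorphism between $R_\chi$ and the spherical algebra in \cite[Theorem 1.4]{Go}, for all parameters, written in the normalisation of \ref{cher}.

\subsection{The groups $G_7$, $G_{11}$ and $G_{19}$}
Let $Q$ have type $\widetilde E_6$, $\widetilde E_7$ or $\widetilde E_8$, with any orientation, and let $\delta$ be the minimal imaginary root. Take $V=\rp(Q,\delta)$, and let $G$ be the identity component of the kernel of the defect character of $GL(\delta)/\C^*$. We use the classification of representations of $Q$, \cite{R}, and King's description of semistability, \cite{K}.

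The null cone consists of the representations which are not regular. These are sums of indecomposables with real roots as dimension vectors, so there are finitely many up to isomorphism. Each has a summand of non--zero defect, and scaling this summand shows that its isomorphism class is one $G$--orbit. Thus $V$ is visible. A general representation is simple regular, so $V$ is stable and locally free, with $r=2$. Theorem \ref{main} applies.

The remaining non--zero closed orbits are the sums of the simple regular modules $N$ in one of the three exceptional tubes. For a tube of rank $p$ the space $E$ is that of the cyclic quiver of length $p$ with dimension vector $(1,\dots,1)$, and $f=\prod_Na_N$, where $a_N$ is the arrow leaving $N$. So $W$ has three orbits of hyperplanes, with orders $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. By the Shephard--Todd list, $W$ is $G_7$, $G_{11}$ or $G_{19}$.

The determinantal semi--invariant attached to $N$ in \cite{S} vanishes at $X$ exactly when $\mathrm{Hom}(N,X)\neq0$. Its lowest term is thus a positive power of $a_N$ on the slice belonging to the tube of $N$, and a constant on the other two. Hence the roots of the three polynomials $b_H$ can be chosen freely. It follows that \emph{every} spherical algebra of these three groups is of the form $R_\chi$.

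\subsection{The group $G_8$}
Here is an exceptional example which is not stable. Let
$$G=SL_2\times\{(g_0,g_1)\in GL_4^2:\det g_0=\det g_1\},\qquad V=V_0\oplus\C^4,\qquad V_0=\C^2\otimes\mathrm{Mat}_4(\C).$$
This is the framed Kronecker quiver with dimension vector $e_\infty+4\delta$. The summand $V_0$ is a $\theta$--representation for $E_7$, so it is visible, and its Weyl group is $G_8$, \cite{V}. The scalars in $GL_4^2$ show that $V$ and $V_0$ have the same invariants.

Take a minimal vector in $\mu^{-1}(0)$. Its three real moment maps for $U(4)^2$ are multiples of the defect. A hyperk\"ahler rotation, which does not affect whether the two framing arrows both vanish, turns it into a semisimple module over a deformed preprojective algebra $\Pi^\lambda$, with $\lambda$ a multiple of the defect. Let $\beta=e_\infty+ae_0+be_1$ be the dimension vector of the simple summand involving the framing vertex. If $\lambda\neq0$ then $a=b$. With $p=1-q$, where $q$ is the Tits form,
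$$p(\beta)=a-(a-b)^2\le\min(a,b)\,p(\delta).$$
But $p(\beta)>\sum p(\beta_t)$ for every proper decomposition of $\beta$ into positive roots orthogonal to $\lambda$, by \cite[Theorem 1.2]{CB}. So $\beta=e_\infty$.

Thus all closed orbits in $\mu^{-1}(0)$ lie in $V_0\oplus V_0^*$, and $V$ is visible by Proposition \ref{finite}. The group $M^\circ$ is the diagonal torus acting on $E_0=\C^4$, so $V$ is locally free and (T) holds. Hence $R_\chi$ is a spherical algebra of $G_8$ for each $\chi$ in the one--dimensional space of characters.

\subsection{Condition (T) is not automatic}
Let $SL_2\times\C^*$ act on $\C^2\oplus\C^2$, with $\C^*$ scaling the first summand only. There are five orbits, and the open one has trivial stabiliser. The stabiliser of $(e_1,e_1)$ is one--dimensional and unipotent, so (T) fails. By Lemmas \ref{flat} and \ref{trace}, every $R_\chi$ has finite dimension at least two. It is therefore not a domain, whereas spherical algebras are domains.

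\subsection{Local freeness cannot be dropped}
Let $G=\mathrm{Spin}_9$ act on its spin representation $V=\C^{16}$. This is a symmetric space, so it is visible and stable, and $P=\C[q]$ with $q=\sum x_i^2$. The algebra $A$ is shown to be non--reduced in \cite{BLLT}. The failure survives quantisation.

\begin{prop}
The algebra $R_0$ is not a domain, and its action on $P$ is not faithful.
\end{prop}

\begin{proof}
Let $\mathbf E$ be the Euler operator and $\nabla^2$ the Laplacian. Consider the invariant operator
$$C=\sum_{i<j}(x_i\partial_j-x_j\partial_i)^2=\nabla^2\circ q-4\mathbf E-32-\mathbf E(\mathbf E+14).$$
It kills $P$. Since $G$ is transitive on each non--zero level set of $q$, we have $q^NC\in D(V)\tau(\g)$ for large $N$. The element $q^N$ is non--zero in $R_0$. So it is enough to show that $C\notin D(V)\tau(\g)$.

Regard $V$ as a half--spin representation of $\mathrm{Spin}_{10}$, and let $O\subset V\setminus\{0\}$ be the smooth closed subvariety of pure spinors. It has codimension five and lies in $\{q=0\}$. The spinor variety $O/\C^*$ has canonical bundle $\mathcal O(-8)$, so $O$ carries a $G$--invariant volume form of weight $8$. The $D$--module $\mathcal H^5_O(\mathcal O_{V\setminus\{0\}})$ contains $\omega_O\otimes\omega_V^{-1}$. It therefore has a non--zero section $m$ with
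$$\tau(\g)m=0,\qquad qm=0,\qquad \mathbf Em=(8-16)m.$$
These give $Cm=48m\neq0$, as required.
\end{proof}

In particular the description of the kernel of the radial parts map in \cite{BLNS}, proved there for symmetric spaces whose spherical algebra is simple, does not extend to all symmetric spaces.

\end{document}
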